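\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}

\begin{document}

\title{On multiplicativity for channels covariant with respect to the
maximum commutative group, and nonadditivity for Weyl channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a sharp bound for the Schatten $q$-norm, $1\le q\le 2$, of
the output of $\Phi\otimes Id$, where $\Phi$ is any completely
positive map covariant with respect to the maximum commutative group
of unitaries. The maximal output $q$-norm of such a map is therefore
multiplicative, in every dimension and with every second map. The
known additivity theorems for this class are the limit $q\to 1$.
We then show that additivity fails for Weyl channels without this
covariance. In every large dimension $d$, prime or not, there is a
Weyl channel whose Holevo bound is $o(1)$ and whose classical capacity
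is at least $(\log d)^{1/3}/\log\log d$. The same holds for
multi-qubit Pauli channels.
\end{abstract}

\section{Introduction}

All Hilbert spaces below are finite-dimensional and logarithms are
natural. We write $\sigma(H)$ for the set of states in $H$,
$S(\rho)=-\Tr\rho\log\rho$ for the von Neumann entropy and
$\|x\|_q=(\Tr|x|^q)^{1/q}$ for the Schatten norm. The R\'enyi entropy
is $S_q(\rho)=\frac{q}{1-q}\log\|\rho\|_q$, with $S_1=S$. A channel
is a completely positive trace-preserving map. Its Holevo bound is
$$
C_1(\Phi)=\sup_{\pi_j,\rho_j}\Big[S\Big(\sum_j\pi_j\Phi(\rho_j)\Big)
-\sum_j\pi_jS(\Phi(\rho_j))\Big],
$$
and its classical capacity is
$C(\Phi)=\sup_n\frac1nC_1(\Phi^{\otimes n})$ (\cite{H98,SW}). Put also
$$
\nu_q(\Phi)=\max_{\rho\in\sigma(H)}\|\Phi(\rho)\|_q,\qquad
S_q^{\min}(\Phi)=\min_{\rho\in\sigma(H)}S_q(\Phi(\rho)).
$$
The additivity problem (\cite{AHW}) asks when $C_1$ and $S_1^{\min}$
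are additive, and when $\nu_q$ is multiplicative, under tensor
products. None of these properties holds for all channels
(\cite{HW,Has}). The gap for $C_1$ can be unbounded (\cite{Wang,CLW}),
and gaps linear in the number of qubits have been reported (see the
account in \cite{Fang5}). So one has to find out which symmetries of
a channel force additivity.

We consider two symmetries. Fix an orthonormal basis
$(e_j)_{j=0}^{d-1}$ of $H$. The unitaries diagonal in this basis form
{\it the maximum commutative group} ${\mathcal U}_d$. We call a map
$\Phi$ {\it covariant} if $\Phi(UxU^*)=U\Phi(x)U^*$ for all
$U\in{\mathcal U}_d$. {\it A Weyl channel} is a channel
\begin{equation}\label{Weyl}
\Phi(x)=\sum_{m,n\in{\mathbb Z}_d}\pi_{m,n}W_{m,n}xW_{m,n}^*,\qquad
W_{m,n}e_j=e^{2\pi ijn/d}e_{j+m},
\end{equation}
where $(\pi_{m,n})$ is a probability distribution. It commutes with
conjugation by every $W_{m,n}$, but need not be covariant in the above
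sense.

King proved multiplicativity, for all $q\ge1$, for unital qubit
channels and for the depolarizing channel (\cite{K02,K03}). Amosov
\cite{Am06} studied the covariant Weyl channels and obtained lower
bounds for $S((\Phi\otimes Id)(x))$ for the phase damping, for the
depolarizing channel in prime dimension and for the two-Pauli channel.
Other special Weyl channels were treated in \cite{FH,NR,Am20}.
Recently additivity was proved for amplitude damping
(\cite{TZBW,Fang,OAI}) and for all channels with a qubit input
(\cite{ZW}). The result closest to ours is due to Wu
\cite[Theorem 4.2]{Wu}: $C_1(\Phi\otimes\Psi)=C_1(\Phi)+C_1(\Psi)$ for
every covariant channel $\Phi$ and every channel $\Psi$. Second-order
coding rates for this class are studied in \cite{SF}. R\'enyi
additivity for generalized amplitude damping is proved in \cite{Fang},
and \cite{ZW} lists manuscripts by Wu and by Pullagurla on R\'enyi
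quantities for qubit channels and for rank-one-reset channels.

Our first theorem passes from entropies to Schatten norms for the
whole covariant class. We write an operator $x$ in $H\otimes K$ as a
block matrix $[x_{ij}]$ with respect to the basis $(e_j)$.

\medskip
{\bf Theorem 1.} {\it Let $\Phi$ be a covariant completely positive
map and $1\le q\le2$. Then for every positive operator $x$ in
$H\otimes K$
\begin{equation}\label{T1}
\|(\Phi\otimes Id)(x)\|_q\le\|\Phi(|\xi\rangle\langle\xi|)\|_q,
\qquad \xi=\sum_{j=0}^{d-1}\|x_{jj}\|_q^{1/2}e_j .
\end{equation}}

Equality holds for $x=|\psi\rangle\langle\psi|\otimes y$, so the bound
is attained for all values of the norms $\|x_{jj}\|_q$.

\medskip
{\bf Theorem 2.} {\it Let $\Phi$ be a covariant completely positive
map. For every completely positive map $\Psi$,
\begin{equation}\label{T2}
\nu_q(\Phi\otimes\Psi)=\nu_q(\Phi)\nu_q(\Psi),\qquad 1\le q\le2 .
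\end{equation}
If $\Phi$ and $\Psi$ are channels, $S_q^{\min}$ is additive for
$1\le q\le 2$. Moreover, for $x\in\sigma(H\otimes K)$,
\begin{equation}\label{Ent}
S((\Phi\otimes Id)(x))\ge S(\Phi(|\psi_p\rangle\langle\psi_p|))
+\sum_{j:\,p_j>0}p_jS(x_{jj}/p_j),
\end{equation}
where $p_j=\Tr x_{jj}$ and $\psi_p=\sum_j\sqrt{p_j}\,e_j$.}

\medskip
What is new in Theorem 2 is the range $q>1$. Additivity of this class
at the level of the von Neumann entropy belongs to \cite{Wu}; we
include (\ref{Ent}) for comparison with \cite{Am06}.

The next theorem shows that these results do not extend to all Weyl
channels.

\medskip
{\bf Theorem 3.} {\it For every sufficiently large $d$ there is a Weyl
channel $\Phi$ in dimension $d$ such that, with
$L=(\log d)^{1/3}/\log\log d$,
$$
C_1(\Phi)\le e^{-L/2},\qquad
C(\Phi)\ge\frac12C_1(\Phi\otimes\Phi)\ge L .
$$
For all $1\le q\le2$ this channel satisfies
\begin{equation}\label{T3}
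S_q^{\min}(\Phi)\ge\log d-e^{-L/2},\qquad
S_q^{\min}(\Phi\otimes\Phi)\le2\log d-2L .
\end{equation}
The same is true for the Weyl channels built on any abelian group of
order $d$, in particular for Pauli channels on $\log_2d$ qubits.}

\medskip
{\bf Remark.} {\it For $q>2$, nonmultiplicative Pauli channels are
obtained by inserting the randomizing maps of \cite{Aub} into the
argument of \cite{HW}. We know of no earlier Weyl or Pauli channel
violating additivity at $q=1$. The ``Weyl-covariant extension'' used
in \cite{Wang} adds a classical input register to a given channel and
is not of the form (\ref{Weyl}). Our construction is probabilistic,
the dimensions it needs are enormous, and we do not obtain a gap
linear in $\log d$. We also leave open whether Theorem 1 holds for
$q>2$.}

\medskip
Theorem 1 is proved in Part 2. Part 3 collects the facts about Weyl
channels that we need. Part 4 contains the proof of Theorem 2 and its
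consequences for the covariant Weyl channels. In Part 5 we study
polynomials in random Weyl operators, and in Part 6 we use them to
prove Theorem 3.

\section{Proof of Theorem 1}

We start with the standard description of covariant maps (see also
\cite[Lemma 4.1]{Wu}). Put $E_{ij}=|e_i\rangle\langle e_j|$.

\medskip
{\bf Lemma 1.} {\it A completely positive map $\Phi$ is covariant if
and only if there are a matrix $M\ge0$ and numbers $a_{ij}\ge0$ such
that
\begin{equation}\label{NF}
\Phi(\rho)=\sum_{i,j}M_{ij}\rho_{ij}E_{ij}
+\sum_{i\ne j}a_{ij}\rho_{jj}E_{ii}.
\end{equation}}

{\bf Proof.}

Under conjugation by ${\mathcal U}_d$ the operators $E_{ij}$,
$i\ne j$, are multiplied by distinct nontrivial characters, while the
$E_{jj}$ are fixed. So covariance means that
$\Phi(E_{ij})=M_{ij}E_{ij}$ for $i\neq j$ and
$\Phi(E_{jj})=M_{jj}E_{jj}+\sum_{i\ne j}a_{ij}E_{ii}$. Here $M$ is a
principal submatrix of the Choi matrix of $\Phi$, and the $a_{ij}$ are
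diagonal entries of the Choi matrix. $\Box$

\medskip
{\bf Proposition 1.} {\it Let $1\le q\le 2$, $M\ge0$ and
$x=[x_{ij}]\ge0$, and let $Y_i\ge0$ be operators in $K$. Put
$r_i=\|x_{ii}\|_q$, $y_i=\|Y_i\|_q$ and
$$
T=[M_{ij}x_{ij}],\quad Y=\bigoplus_iY_i,\quad
t=[M_{ij}\sqrt{r_ir_j}],\quad y={\rm diag}(y_i).
$$
Then $\|T+Y\|_q\le\|t+y\|_q$.}

\medskip
{\bf Remark.} {\it Integrals of logarithms of determinants were used
for block entropy inequalities in \cite{TZBW,OAI}, together with a
joint convexity argument. We estimate the determinant by counting
eigenvalues instead. Step 2 below is the Birman--Schwinger principle,
and the positive parts of matrix pencils that it produces resemble
those in Frenkel's formula \cite{Fr}.}

\medskip
{\bf Proof.}

By continuity we may assume $1<q<2$, $x>0$ and $Y_i>0$. Write
$x_{ij}=X_iX_j^*$ and $M_{ij}=\langle v_i|v_j\rangle$, and put
$A_i=|v_i\rangle\langle v_i|$. Then $T=ZZ^*$, where $Z$ has the block
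rows $\langle v_i|\otimes X_i$. Hence, for $s>0$,
$$
D(s):=\log\frac{\det(s+T+Y)}{\det(s+Y)}
=\log\det\Big(I+\sum_iA_i\otimes B_i(s)\Big),
$$
where $B_i(s)=X_i^*(s+Y_i)^{-1}X_i$. In the same way
$$
D_0(\tau):=\log\frac{\det(\tau+t+y)}{\det(\tau+y)}=\log\det G(\tau),
$$
$$
G(\tau)=I+\sum_ib_i(\tau)A_i,\qquad b_i(\tau)=\frac{r_i}{\tau+y_i}.
$$
Define
$$
w_i(\tau)=-b_i'(\tau)\Tr(G(\tau)^{-1}A_i),\qquad
F_i(u)=\int_u^\infty w_i(\tau)d\tau .
$$
The functions $w_i$ are nonnegative and bounded on $[0,\infty)$, and
\begin{equation}\label{w}
w_i(\tau)=M_{ii}r_i\tau^{-2}+O(\tau^{-3})\quad(\tau\to\infty),
\qquad \sum_iF_i=D_0 .
\end{equation}
Let $n(B>b)$ denote the number of eigenvalues of a Hermitian operator
$B$ that exceed $b$.

{\it Step 1.} We claim that
\begin{equation}\label{count}
D(s)\ge\sum_i\int_0^\infty w_i(\tau)\,n(B_i(s)>b_i(\tau))\,d\tau .
\end{equation}
Fix $s$ and put
$Q(\tau)=I+\sum_iA_i\otimes\min(B_i(s),b_i(\tau))$, the minimum being
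defined by functional calculus. The function $Q$ is continuous and
piecewise smooth, $Q(\infty)=I$, and $\log\det Q(0)\le D(s)$. Apart
from finitely many points,
$$
-Q'(\tau)=-\sum_ib_i'(\tau)A_i\otimes P_i(\tau)\ge0,
$$
where $P_i(\tau)$ is the spectral projection of $B_i(s)$ for
$(b_i(\tau),\infty)$. Since $Q(\tau)\le G(\tau)\otimes I$, we have
$Q(\tau)^{-1}\ge G(\tau)^{-1}\otimes I$. Therefore
$$
-\frac{d}{d\tau}\log\det Q(\tau)=\Tr\big(Q(\tau)^{-1}(-Q'(\tau))\big)
\ge\sum_iw_i(\tau)\Tr P_i(\tau).
$$
Integration over $\tau$ gives (\ref{count}).

{\it Step 2.} Put $\rho_i=x_{ii}/r_i$, so that $\|\rho_i\|_q=1$, and
$$
R_i(\tau)=(\tau+y_i)\rho_i-Y_i .
$$
The nonzero eigenvalues of $B_i(s)$ are those of
$(s+Y_i)^{-1/2}x_{ii}(s+Y_i)^{-1/2}$. By Sylvester's law of inertia,
\begin{equation}\label{BS}
n(B_i(s)>b_i(\tau))=n\big(x_{ii}/b_i(\tau)-Y_i-s>0\big)
=n(R_i(\tau)>s).
\end{equation}
Next, $0\le(\tau+y_i)\rho_i\le Y_i+R_i(\tau)_+$, where the subscript
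denotes the positive part. The triangle inequality gives
$\tau+y_i\le y_i+\|R_i(\tau)_+\|_q$, that is,
\begin{equation}\label{tri}
\Tr R_i(\tau)_+^q\ge\tau^q=\Tr(\tau\rho_i)^q .
\end{equation}

{\it Step 3.} Let $\mu_{ik}>0$ be the eigenvalues of $\rho_i$, and put
$$
D_1(s)=\sum_i\int_0^\infty w_i(\tau)\,n(\tau\rho_i>s)\,d\tau
=\sum_{i,k}F_i(s/\mu_{ik}).
$$
For any Hermitian $R$ we have
$\int_0^\infty qs^{q-1}n(R>s)ds=\Tr R_+^q$. The operator
$R_i(\tau)-\tau\rho_i$ does not depend on $\tau$, so the ordered
eigenvalues of $R_i(\tau)$ and $\tau\rho_i$ differ by a bounded
amount. Thus
$$
\int_0^\infty qs^{q-1}\big|n(R_i(\tau)>s)-n(\tau\rho_i>s)\big|ds
=O(1+\tau^{q-1}).
$$
This is integrable against $w_i(\tau)d\tau$, because $q<2$. Fubini's
theorem and (\ref{count})--(\ref{tri}) now yield
\begin{equation}\label{DD}
\int_0^\infty qs^{q-1}(D(s)-D_1(s))ds\ge
\sum_i\int_0^\infty w_i(\tau)\big(\Tr R_i(\tau)_+^q-\tau^q\big)d\tau
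\ge0 .
\end{equation}

{\it Step 4.} By scaling, there is a constant $0<c_q<\infty$ such that
$$
\int_0^\infty\big[\lambda/s-\log(1+\lambda/s)\big]s^{q-1}ds
=c_q\lambda^q,\qquad\lambda\ge0 .
$$
We have $\Tr T=\sum_{i,k}M_{ii}r_i\mu_{ik}$ and $\sum_k\mu_{ik}^q=1$.
Using (\ref{DD}) and then substituting $s=\mu_{ik}u$, we obtain
\begin{align*}
c_q\big[\Tr(T+Y)^q-\Tr Y^q\big]
&=\int_0^\infty\Big[\frac{\Tr T}{s}-D(s)\Big]s^{q-1}ds\\
&\le\sum_{i,k}\int_0^\infty
\Big[\frac{M_{ii}r_i\mu_{ik}}{s}-F_i(s/\mu_{ik})\Big]s^{q-1}ds\\
&=\sum_i\int_0^\infty\Big[\frac{M_{ii}r_i}{u}-F_i(u)\Big]u^{q-1}du\\
&=\int_0^\infty\Big[\frac{\Tr t}{u}-D_0(u)\Big]u^{q-1}du\\
&=c_q\big[\Tr(t+y)^q-\Tr y^q\big].
\end{align*}
All these integrals converge absolutely (for those containing $F_i$,
use (\ref{w})), and hence so does the left side of (\ref{DD}).
Since $\Tr Y^q=\Tr y^q$, the proposition follows. $\Box$

\medskip
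To prove Theorem 1, take $\Phi$ in the form (\ref{NF}) and put
$Y_i=\sum_{j\ne i}a_{ij}x_{jj}$. Then $(\Phi\otimes Id)(x)=T+Y$. We
have $y_i\le\sum_{j\ne i}a_{ij}r_j$, and so
$0\le t+y\le\Phi(|\xi\rangle\langle\xi|)$. Proposition 1 gives
(\ref{T1}). $\Box$

\section{The Weyl channels}

Let $\Gamma$ be an abelian group of order $d$, and label the basis of
$H$ by its elements. Let ${\mathcal G}=\Gamma\times\widehat\Gamma$,
written additively. For $g=(m,\chi)\in{\mathcal G}$ define
$W_ge_j=\chi(j)e_{j+m}$. The choice $\Gamma={\mathbb Z}_d$ gives the
operators in (\ref{Weyl}), and $\Gamma={\mathbb Z}_2^n$ gives the
Pauli operators up to phases. We have
$$
W_gW_h=\omega(g,h)W_hW_g,\qquad \Tr W_g^*W_h=d\,\delta_{g,h}.
$$
Here $\omega$ is a character in each argument, and this character is
nontrivial whenever the other argument is nonzero. Up to phases,
$W_gW_h$ equals $W_{g+h}$, $W_g^*$ equals $W_{-g}$, and the transpose
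$W_{(m,\chi)}^T$ equals $W_{(-m,\chi)}$.

A Weyl channel $\Phi(x)=\sum_g\pi_gW_gxW_g^*$ satisfies
$\Phi(W_h)=\lambda_hW_h$ with $\lambda_h=\sum_g\pi_g\omega(g,h)$.
Consequently
\begin{equation}\label{pur}
\Tr\Phi(\rho)^2=\frac1d\sum_{h\in{\mathcal G}}
|\lambda_h|^2|\Tr\rho W_h|^2 .
\end{equation}
The conjugates $W_g\rho W_g^*$ of a state have the same output entropy
and average to $I/d$. Hence (\cite{H02})
\begin{equation}\label{chi}
C_1(\Phi)=\log d-S_1^{\min}(\Phi).
\end{equation}
This also applies to $\Phi^{\otimes n}$, which is a Weyl channel for
the group $\Gamma^n$.

For a unit vector $\psi$ put $f(g)=|\langle\psi|W_g\psi\rangle|^2$.
Then $f(g)=\Tr(PW_gPW_g^*)$ with $P=|\psi\rangle\langle\psi|$.
Expanding $P$ in the basis $(W_h)$ we get
\begin{equation}\label{Four}
f(g)=\frac1d\sum_{h\in{\mathcal G}}f(h)\omega(g,h),\qquad
\frac1d\sum_{h\in{\mathcal G}}f(h)=f(0)=1 .
\end{equation}

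\section{The covariant channels}

{\bf Proof of Theorem 2.}

Let $\rho$ be an input state for $\Phi\otimes\Psi$ and
$x=(Id\otimes\Psi)(\rho)$. Then $x_{jj}=\Psi(\rho_{jj})$, so the vector
in (\ref{T1}) satisfies
$\|\xi\|^2\le\nu_q(\Psi)\sum_j\Tr\rho_{jj}=\nu_q(\Psi)$. Thus
$\nu_q(\Phi\otimes\Psi)\le\nu_q(\Phi)\nu_q(\Psi)$, and product states
give the opposite inequality. For channels and $q>1$ this is the
additivity of $S_q^{\min}$. As $q\downarrow1$, $S_q$ increases to $S$,
uniformly on states by Dini's theorem. This gives the case $q=1$.

For a state $x$, inequality (\ref{T1}) can be written as
$$
S_q((\Phi\otimes Id)(x))\ge
S_q\Big(\Phi\Big(\frac{|\xi\rangle\langle\xi|}{\|\xi\|^2}\Big)\Big)
+\frac{q}{1-q}\log\sum_{j:\,p_j>0}p_j\|x_{jj}/p_j\|_q .
$$
Let $q\downarrow1$. Then $\xi\to\psi_p$, and
$\|\rho\|_q=1-(q-1)S(\rho)+o(q-1)$ for each state $\rho$. The limit is
(\ref{Ent}). $\Box$

\medskip
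{\bf Proposition 2.} {\it The channel (\ref{Weyl}) is covariant if and
only if $\pi_{m,n}$ does not depend on $n$ for each $m\ne0$. In this
case
$$
C(\Phi)=\log d-\min_pS(\Phi(|\psi_p\rangle\langle\psi_p|)).
$$
A code with $e^{NR}$ equiprobable messages for $N$ uses of $\Phi$ is
decoded correctly with probability at most
$$
\exp\Big(-N\frac{q-1}{q}\big[R-\log d+S_q^{\min}(\Phi)\big]\Big),
\qquad1<q\le2 .
$$
For $R>C(\Phi)$ and $q$ close to $1$ this decays exponentially.}

\medskip
{\bf Proof.}

We have
$\Phi(E_{jl})=\sum_m\big(\sum_n\pi_{m,n}e^{2\pi in(j-l)/d}\big)
E_{j+m,l+m}$. By Lemma 1, covariance means that the inner sum vanishes
whenever $m\ne0$ and $j\ne l$. This is the stated condition. The
capacity formula follows from Theorem 2 and (\ref{chi}), because every
unit vector has the form $U\psi_p$ with $U\in{\mathcal U}_d$.

The last bound is the standard consequence of multiplicativity
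(\cite{KW}). If $\Pi_a$ are the decoding operators, H\"older's
inequality bounds the success probability for the message $a$ by
$\nu_q(\Phi)^N(\Tr\Pi_a)^{1-1/q}$. By concavity the average over $a$ is
at most $\nu_q(\Phi)^N(d^Ne^{-NR})^{1-1/q}$. $\Box$

\medskip
{\bf Remark.} {\it Up to a Fourier change of basis these are the
covariant Weyl channels of \cite{Am06}. For the phase damping
$\sum_n\pi_{0,n}W_{0,n}xW_{0,n}^*$ and $p_j=1/d$, the vectors
$W_{0,n}\psi_p$ are orthonormal, and (\ref{Ent}) becomes Theorem 1 of
\cite{Am06}. For the depolarizing channel (\ref{Ent}) holds in every
basis and every dimension; bases unbiased to an eigenbasis of $\Tr_Kx$
give Theorem 2 of \cite{Am06}. The two-Pauli channel is covariant in
the eigenbasis of $\sigma_x$ for all values of its parameter.}

\section{Random Weyl operators}

The idea behind Theorem 3 is as follows. Let the noise be a product of
$r$ operators chosen from a list of $k$ Weyl operators. Two such errors
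acting on a maximally entangled state show only their product, so the
division of the $2r$ factors between the two channels is lost. This
saves entropy of about $\log\binom{2r}{r}$. We must show that a single
use allows no comparable saving when the list is random.

Lemma 2 is a Fourier estimate of the kind used in \cite{FH,AS}. It is
too weak by itself, and we shall apply it to a high power of a
polynomial in the Weyl operators. Lemmas 3 and 4 control the
coefficients of this power. They are a uniform version of Speicher's
observation \cite{Sp} that random commutation signs imitate free
independence, and they replace the Haagerup inequality used in
\cite{Col}.

From now on $d$ is large, and all asymptotic statements are uniform in
$\Gamma$. Put
$$
\ell=\log d,\qquad r=\lceil4L\rceil,\qquad k=\lceil\ell^{200r}\rceil .
$$
Then $\log k\sim800\,\ell^{1/3}$, and therefore
\begin{equation}\label{par}
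r^2\log k=o(\ell),\qquad \sqrt{r\ell}\,\log k=o(\ell),\qquad
r\le\ell=k^{o(1)}.
\end{equation}

Choose $g_1,\dots,g_k\in{\mathcal G}$ independently and uniformly. For
$1\le i\le k$ put $g_{k+i}=-g_i$, $V_i=W_{g_i}$ and $V_{k+i}=V_i^*$.
We regard $y\in{\mathbb Z}_{\ge0}^{2k}$ as a multiset of size
$|y|=\sum_ay_a$ and write
$$
g(y)=\sum_ay_ag_a,\qquad V^y=V_1^{y_1}\cdots V_{2k}^{y_{2k}} .
$$
The operator $V^y$ equals $W_{g(y)}$ up to a phase. Moreover,
\begin{equation}\label{theta}
V^xV^y=\theta(x,y)V^{x+y},\qquad
\theta(x,y)\overline{\theta(y,x)}=\omega(g(x),g(y)),
\end{equation}
where $\theta(x,y)=\prod_{a>b}\omega(g_a,g_b)^{x_ay_b}$ is
multiplicative in each argument.

{\it A signed set} is a subset $u$ of $\{1,\dots,2k\}$ containing at
most one element of each pair $\{i,k+i\}$. Its {\it support} is the
set of those $i\le k$ for which it contains one. If nonempty signed
sets have pairwise disjoint supports, the corresponding elements
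$g(u)$ are independent and uniform in ${\mathcal G}$. A probability
distribution on signed sets is called {\it spread} if each $i\le k$
belongs to the support with probability at most $\eta:=k^{-1/3}$.

\medskip
{\bf Lemma 2.} {\it With probability $1-o(1)$, for every unit vector
$\psi$, every $g_0\in{\mathcal G}$ and every integer
$1\le m\le\ell/\log(2k)$,
\begin{equation}\label{L2}
\sum_{|y|=m}f(g_0+g(y))\le\Big(\frac{e^8\sqrt{k\ell}}{m}\Big)^m .
\end{equation}}

{\bf Proof.}

For $h\ne0$ the variables $\omega(g_i,h)$, $i\le k$, are independent
and have mean zero. By Hoeffding's inequality, with probability at
least $1-2d^2e^{-9\ell/2}$,
$$
\Big|\sum_{a=1}^{2k}\omega(g_a,h)\Big|
=2\Big|\sum_{i=1}^k{\rm Re}\,\omega(g_i,h)\Big|\le6\sqrt{k\ell}
\qquad\mbox{for all }h\ne0 .
$$
Assume this. The sum $Z_m(h)=\sum_{|y|=m}\omega(g(y),h)$ is the
coefficient of $z^m$ in $\prod_a(1-z\omega(g_a,h))^{-1}$. On the circle
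$|z|=m/\sqrt{k\ell}\le1/2$, and for $h\neq 0$, expansion of the
logarithm bounds the modulus of this product by
$$
\exp\big(6\sqrt{k\ell}\,|z|+2k|z|^2\big)=\exp(6m+2m^2/\ell)\le e^{7m}.
$$
Cauchy's estimate gives $|Z_m(h)|\le(e^7\sqrt{k\ell}/m)^m$. Also
$Z_m(0)\le(2k)^m\le d$. By (\ref{Four}) the left side of (\ref{L2}) is
at most
$$
\frac1d\sum_hf(h)|Z_m(h)|\le1+\Big(\frac{e^7\sqrt{k\ell}}{m}\Big)^m,
$$
which implies (\ref{L2}). $\Box$

\medskip
{\bf Lemma 3.} {\it With probability $1-o(1)$ the following holds for
all $1\le s\le2r$ and all spread distributions $\mu$ on signed sets of
size $s$. The matrix
$$
A_\mu(u,v)=\sqrt{\mu(u)\mu(v)}\;\omega(g(u),g(v))\,
{\bf 1}_{u\cap v=\emptyset}
$$
has operator norm at most $2k^{-1/80}$.}

\medskip
{\bf Proof.}

Put $\gamma=k^{-1/20}$ and $n=\lceil k^{1/8}\rceil$. {\it A
configuration} is a list $v_1,\dots,v_n$, $u_1,u_1',\dots,u_n,u_n'$ of
signed sets of a common size $s\le2r$ with pairwise disjoint supports.
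Put
$$
\varphi(h)=\frac1n\sum_{a=1}^n\omega(h,g(v_a)),\qquad
\Delta=\{h\in{\mathcal G}:|\varphi(h)|^2\ge\gamma/4\}.
$$
The configuration is {\it bad} if $g(u_b)-g(u_b')\in\Delta$ for all
$b$.

{\it Step 1. With probability $1-o(1)$ there is no bad configuration.}
Let ${\mathcal E}$ be the event that $\sum_{i\le k}c_ig_i\ne0$ for
every $c\in{\mathbb Z}^k$ that satisfies $\sum_i|c_i|\le640r^2$ and has
a coordinate equal to $\pm1$. Each such sum is uniform in
${\mathcal G}$. So ${\mathcal E}$ fails with probability at most
$(2k+1)^{640r^2}d^{-2}$, which is $o(1)$ by (\ref{par}).

Fix a configuration and put $p=80s$. The mean of $|\varphi|^{2p}$ over
${\mathcal G}$ is $n^{-2p}$ times the number of tuples
$(a_1,\dots,a_{2p})$ with
$$
g(v_{a_1})+\dots+g(v_{a_p})=g(v_{a_{p+1}})+\dots+g(v_{a_{2p}}).
$$
We have $2ps\le640r^2$. Hence on ${\mathcal E}$ no index occurs exactly
once in such a tuple. The tuple then takes at most $p$ values, so there
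are at most $n^pp^{2p}$ tuples. By Markov's inequality, on
${\mathcal E}$,
\begin{equation}\label{dens}
\frac{|\Delta|}{|{\mathcal G}|}\le\Big(\frac{4p^2}{\gamma n}\Big)^p
\le(4p^2k^{-3/40})^p\le(2k)^{-p/20}=(2k)^{-4s}.
\end{equation}
The set $\Delta$ depends only on the elements $g(v_a)$. Given these,
the $n$ differences $g(u_b)-g(u_b')$ are independent and uniform. So
the probability that the configuration is bad and
$|\Delta|/|{\mathcal G}|\le(2k)^{-4s}$ is at most $(2k)^{-4sn}$. There
are at most $(2k)^{3sn}$ configurations for each $s$, and
$\sum_{s\ge1}(2k)^{-sn}=o(1)$.

{\it Step 2. If there is no bad configuration, every spread $\mu$
satisfies}
\begin{equation}\label{C4}
\sum_{u,u'}\mu(u)\mu(u')
\Big|\sum_v\mu(v)\,\omega(g(u)-g(u'),g(v))\Big|^2\le\gamma .
\end{equation}
Here the $g_i$ are fixed. Suppose (\ref{C4}) fails, and draw
$v_1,\dots,v_n,u,u'$ independently from $\mu$. By Jensen's inequality
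the mean of $|\varphi(g(u)-g(u'))|^2$ exceeds $\gamma$. The probability
that two of the $v_a$ have intersecting supports is at most
$n^2s\eta\le\gamma/4$. Since $|\varphi|\le1$, we can fix
$v_1,\dots,v_n$ with disjoint supports for which the mean over $u,u'$
is at least $3\gamma/4$. Then $g(u)-g(u')\in\Delta$ with probability at
least $\gamma/2$.

Now choose the pairs $(u_b,u_b')$ one after another. At each stage at
most $3ns$ indices have been used. The supports of a random pair meet
these indices, or each other, with probability at most
$(6n+1)s\eta<\gamma/2$. So a suitable next pair always exists, and we
obtain a bad configuration. This proves (\ref{C4}).

{\it Step 3.} Let $A$ be the matrix $A_\mu$ without the indicator. The
left side of (\ref{C4}) is $\Tr(AA^*)^2$, so $A$ has operator norm at
most $\gamma^{1/4}=k^{-1/80}$. Finally,
$\|A-A_\mu\|_2\le\sqrt{s\eta}\le k^{-1/80}$. $\Box$

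\medskip
From now on we fix $g_1,\dots,g_k$ for which the conclusions of Lemmas
2 and 3 hold. For finitely supported functions $a,b$ on multisets put
$$
(a*b)(z)=\sum_{x+y=z}\theta(x,y)a(x)b(y).
$$
By (\ref{theta}),
$\big(\sum a(x)V^x\big)\big(\sum b(y)V^y\big)=\sum(a*b)(z)V^z$. We
write $\|\cdot\|$ for the Euclidean norm of such functions. Different
multisets are kept distinct even if their operators are proportional.

\medskip
{\bf Lemma 4.} {\it Let $a$ be supported on signed sets of size $2j$,
$1\le j\le r$, and suppose that $|a|^2$ is a spread probability
distribution. Let $b$ be supported on multisets of size $m$, where
$m+2j\le\ell$. Then $\|a*b\|^2\le2\|b\|^2$.}

\medskip
{\bf Proof.}

We have
$$
\|a*b\|^2=\sum_{x+y=x'+y'}a(x)b(y)\theta(x,y)\,
\overline{a(x')b(y')\theta(x',y')} .
$$
Put $w=x\cap x'$, $u=x\setminus w$ and $v=x'\setminus w$. The sets $u$
and $v$ are disjoint and have a common size $s$. The equation
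$x+y=x'+y'$ says that $y=v+e$ and $y'=u+e$ for a unique multiset $e$.
By (\ref{theta}),
$$
\theta(w+u,v+e)\overline{\theta(w+v,u+e)}
=\omega(g(u),g(v))\;\overline{\theta(w,u)}\theta(u,e)\;
\theta(w,v)\overline{\theta(v,e)} .
$$
Introduce the vectors
$$
\alpha_u=\big(a(w+u)\overline{\theta(w,u)}\big)_w,\qquad
\beta_u=\big(\overline{b(u+e)}\theta(u,e)\big)_e .
$$
Then $\|a*b\|^2=\sum_{s=0}^{2j}J_s$, where
$$
J_s=\sum_{|u|=|v|=s,\ u\cap v=\emptyset}\omega(g(u),g(v))\,
\langle\alpha_v\otimes\beta_v|\alpha_u\otimes\beta_u\rangle
$$
and $u,v$ run over signed sets. Clearly $J_0=\|b\|^2$.

For $s\ge1$ put $\mu(u)=\|\alpha_u\|^2/\binom{2j}{s}$. This is the law
of a uniform $s$-element subset of a set drawn from $|a|^2$, so it is
spread. Omit the $u$ with $\alpha_u=0$ and put
$\zeta_u=\alpha_u\otimes\beta_u/\|\alpha_u\|$. By Lemma 3,
$$
|J_s|=\binom{2j}{s}\Big|\sum_{u,v}A_\mu(u,v)
\langle\zeta_v|\zeta_u\rangle\Big|
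\le2k^{-1/80}\binom{2j}{s}\sum_u\|\beta_u\|^2 .
$$
A multiset of size $m$ contains at most $\binom ms$ sets of size $s$,
so $\sum_u\|\beta_u\|^2\le\binom ms\|b\|^2$. It remains to note that
$$
2k^{-1/80}\sum_s\binom{2j}{s}\binom ms
=2k^{-1/80}\binom{m+2j}{2j}\le2\ell^{-5r/2}\ell^{2r}\le1 .
$$
$\Box$

\medskip
Let ${\mathcal X}_j$ be the family of signed sets with $j$ elements in
$\{1,\dots,k\}$ and $j$ elements in $\{k+1,\dots,2k\}$.

\medskip
{\bf Proposition 3.} {\it For every unit vector $\psi$ and
$1\le j\le r$,
$$
B_j:=\sum_{x\in{\mathcal X}_j}f(g(x))\le2\Big(\frac{k}{4r}\Big)^j .
$$}

{\bf Proof.}

We may assume $B_j\ge(k/4r)^j$. Put
$$
a(x)=B_j^{-1/2}\,\overline{\langle\psi|V^x\psi\rangle}
\quad(x\in{\mathcal X}_j),\qquad
T=\sum_{x\in{\mathcal X}_j}a(x)V^x .
$$
Then $\|a\|=1$ and $\langle\psi|T\psi\rangle=B_j^{1/2}$. Exchanging $i$
and $k+i$ for all $i$ is an involution of ${\mathcal X}_j$. It replaces
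$V^x$ by a phase multiple of its adjoint, and hence replaces $a(x)V^x$
by its adjoint. So $T$ is Hermitian.

The distribution $|a|^2$ is spread. Indeed, apply Lemma 2 with
$g_0=\pm g_i$ and $m=2j-1$. The probability that $i$ belongs to the
support is at most
$$
2\big(e^8\sqrt{k\ell}\big)^{2j-1}\Big(\frac{4r}{k}\Big)^j
\le k^{-1/2}(4e^{16}r\ell)^j\le k^{-1/2}\ell^{2r}\le\eta .
$$

Let $t$ be the least even integer with $R:=2jt\ge2e^8\sqrt{r\ell}$.
Then $R\le2e^8\sqrt{r\ell}+4r\le\ell/\log(2k)$ by (\ref{par}).
Repeated use of Lemma 4 gives $T^t=\sum_{|z|=R}c(z)V^z$ with
$\|c\|^2\le2^t$. By Jensen's inequality, the Cauchy--Schwarz inequality
and Lemma 2,
$$
B_j^t\le\langle\psi|T^t\psi\rangle^2\le2^t\sum_{|z|=R}f(g(z))
\le2^t\Big(\frac{e^{16}k\ell}{R^2}\Big)^{jt}
\le2^t\Big(\frac{k}{4r}\Big)^{jt}.
$$
Taking the $t$-th root completes the proof. $\Box$

\section{Estimating the output entropy}

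Put $\kappa=\binom kr$ and consider the Weyl channel
$$
\Xi(\rho)=\frac1\kappa\sum_{I\subset\{1,\dots,k\},\ |I|=r}
W_{g(I)}\rho W_{g(I)}^* .
$$

{\bf Proposition 4.} {\it $\Tr\Xi(\rho)^2\le2/\kappa$ for every
$\rho\in\sigma(H)$.}

\medskip
{\bf Proof.}

By convexity it suffices to take $\rho=|\psi\rangle\langle\psi|$. Then
$\Tr\Xi(\rho)^2=\kappa^{-2}\sum_{I,J}f(g(I)-g(J))$. If
$|I\setminus J|=j$, then $g(I)-g(J)=g(x)$, where $x\in{\mathcal X}_j$
consists of $I\setminus J$ and $k+(J\setminus I)$. Each $x$ arises from
$\binom{k-2j}{r-j}\le\binom{k-j}{r-j}\le\kappa(r/k)^j$ pairs. By
Proposition 3,
$$
\Tr\Xi(\rho)^2\le\frac1\kappa
\Big(1+\sum_{j=1}^r\Big(\frac rk\Big)^jB_j\Big)
\le\frac1\kappa\Big(1+2\sum_{j\ge1}4^{-j}\Big)\le\frac2\kappa .
$$
$\Box$

\medskip
{\bf Proof of Theorem 3.}

{\it The channel.} We first add noise from a small-bias set, as in
\cite{AS}. By (\ref{par}), $\kappa\le k^r\le d$. So
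$N=\lceil de^{r/6}/\kappa\rceil$ is at most $2de^{r/6}/\kappa$.
Hoeffding's inequality, applied to real and imaginary parts, shows that
there are $z_1,\dots,z_N\in{\mathcal G}$ with
$$
\Big|\frac1N\sum_{a=1}^N\omega(z_a,h)\Big|^2\le\frac{18\ell}{N}
\qquad\mbox{for all }h\ne0 ,
$$
since a uniform choice fails with probability at most
$4d^2e^{-9\ell/2}<1$. Put
$$
\Theta(\rho)=\frac1N\sum_{a=1}^NW_{z_a}\Xi(\rho)W_{z_a}^*
=\sum_g\pi_gW_g\rho W_g^* .
$$
The distribution $\pi$ is supported on the set $\Sigma$ of elements
$z_a+g(I)$, $|I|=r$. Define
$$
\Theta'(\rho)=\sum_g\pi_gW_g^T\rho\,(W_g^T)^*,\qquad
\Phi=\frac12(\Theta+\Theta').
$$
These are Weyl channels.

{\it One use.} By (\ref{pur}) and Proposition 4,
\begin{equation}\label{one}
\Tr\Theta(\rho)^2\le\frac1d+\frac{18\ell}{N}\Tr\Xi(\rho)^2
\le\frac{1+36\ell e^{-r/6}}{d}.
\end{equation}
The adjoint channel $\Theta^*$ has the complex conjugate eigenvalues,
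so by (\ref{pur}) it obeys the same final bound. So does $\Theta'$,
because $\Theta'(\rho)=(\Theta^*(\rho^T))^T$, and so does $\Phi$ by
convexity. For $1\le q\le2$ and large $d$ we get
$$
S_q^{\min}(\Phi)\ge S_2^{\min}(\Phi)\ge\ell-36\ell e^{-r/6}
\ge\ell-e^{-L/2}.
$$

{\it Two uses.} As in \cite{HW,Has}, take the input
$\Omega=d^{-1/2}\sum_je_j\otimes e_j$. We have
$$
(W_g\otimes W_{g'}^T)\Omega=(W_gW_{g'}\otimes I)\Omega,
$$
and up to a phase this vector depends only on $g+g'$. Hence
$(\Theta\otimes\Theta')(|\Omega\rangle\langle\Omega|)$ has rank at most
$|\Sigma+\Sigma|$. By symmetry the same holds for
$\Theta'\otimes\Theta$. The element $g(I)+g(J)$ is determined by a
multiset of size $2r$ in $\{1,\dots,k\}$. Therefore
\begin{align*}
|\Sigma+\Sigma|&\le N^2\binom{k+2r-1}{2r}
\le4d^2e^{r/3}\Big(\frac{k+2r}{k-r}\Big)^{2r}\binom{2r}{r}^{-1}\\
&\le8(2r+1)\,d^2e^{r/3}4^{-r}.
\end{align*}
The state $(\Phi\otimes\Phi)(|\Omega\rangle\langle\Omega|)$ is an equal
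mixture of four states. Two of them have entropy at most
$\log|\Sigma+\Sigma|$, and the other two at most $2\ell$. So its
entropy is at most
$$
\log4+\ell+\frac12\log|\Sigma+\Sigma|
\le2\ell-\frac r2\Big(\log4-\frac13\Big)+O(\log r).
$$
Since $\log4-\frac13>1$, this is at most $2\ell-r/2\le2\ell-2L$ for
large $d$. As $S_q\le S$ for $q\ge1$, we have proved (\ref{T3}). The
bounds on $C_1(\Phi)$ and $C_1(\Phi\otimes\Phi)$ follow from
(\ref{chi}). $\Box$

\medskip
{\bf Remark.} {\it For prime $d$ the group ${\mathbb Z}_d^2$ is the
union of $d+1$ lines through the origin. The channel of Theorem 3 is
then a convex combination of phase dampings in mutually unbiased bases.
Thus a decomposition into phase dampings, which is the starting point
of the proofs in \cite{K03,Am06}, does not by itself imply additivity.}

\end{document}
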